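\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{C}[Th]{Corollary}
\newtheorem{D}[Th]{Definition}
\newtheorem{Proposition}[Th]{Proposition}
\newtheorem{R}[Th]{Remark}
\newcommand{\Co}{\mathbb C}
\newcommand{\PP}{\mathbb P^2}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\DD}{\mathcal D}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\U}{\mathcal U}
\newcommand{\Zol}{\.Zo{\l}\k{a}dek}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\ \ \ $\Box$\medskip}

\title{On Planar Polynomial Vector Fields with Several Centers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
By a theorem of Dulac, a quadratic vector field with a center has a rational
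integrating factor. \Zol\ conjectured that in degree three only one more
mechanism, reversibility, produces centers. We prove such an alternative for all
cubic fields with at least two centers, real or complex. Either the field has a
rational integrating factor, or its centers are collinear and arise from a
pull-back by a rational map. For two real centers the second case means that the
field is algebraically reversible about the line joining them. We prove a similar
alternative in every degree $d$ for fields with more than $(d-2)^2$ centers. For
$d=2$ this is Dulac's theorem.
\end{abstract}

\section{Introduction.}
Let $P,Q$ be polynomials of degree at most $d$, and consider the system
\begin{equation}\label{sys}
\frac{dx}{dt}=P(x,y),\qquad \frac{dy}{dt}=Q(x,y).
\end{equation}
A non-degenerate equilibrium of a real system is a {\em center} if all nearby
trajectories are closed. The Poincar\'e Center-Focus problem is to describe the
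systems (\ref{sys}) that have a center.

Polar coordinates turn this into the center problem for an equation
$dv/d\theta=\sum_i a_i(\theta)v^{i+1}$ with trigonometric polynomial
coefficients. Brudnyi [Br1] proved that on a compact set of parameters the center
set is cut out by continuous functions of finitely many moments of the $a_i$. All
moments vanish exactly at the {\em universal} centers. These satisfy a composition
condition: the equation is a pull-back by a map under which the period becomes a
contractible loop [Br2].

Such results give equations for the center set. They leave open the structural
question: {\em is every center explained either by integrability or by a
composition?} Here we answer this question for systems with sufficiently many
centers. In degree three, two centers are enough. We compute no focal values.
Instead we deform the system by moving its centers from one leaf to another, and
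we study the restriction of these deformations to a straight line.

\section{Formulation of Main Results.}
{\bf 2.1. Foliations and Centers.} We work over $\Co$. Let $V_k$ be the space of
homogeneous polynomials of degree $k$ in $X_0,X_1,X_2$. Let $\F_d$ be the set of
forms $\omega=\sum A_i\,dX_i$, where the $A_i\in V_{d+1}$ have no common factor
and $\sum X_iA_i=0$. Such a form defines a foliation of degree $d$ on $\PP$. In an
affine chart we write it as $a\,dx+b\,dy$. After common factors are removed, the
form $Q\,dx-P\,dy$ of (\ref{sys}) belongs to $\F_{d'}$ for some $d'\le d$.

A point $c$ is a {\em center} of $\omega$ if $\omega=g\,dH$ near $c$, where $g$
and $H$ are holomorphic, $g(c)\ne0$, $H(c)=0$, and $c$ is a non-degenerate
critical point of $H$. The two branches of $\{H=0\}$ are the {\em separatrices}.
By the Poincar\'e--Lyapunov theorem, real centers are centers in this sense.

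\medskip\noindent
{\bf 2.2. Two Mechanisms.}
\begin{D}
The form $\omega$ is {\em Darboux integrable} if $r\omega$ is closed for some
rational function $r\ne0$.
\end{D}
In this case there is a first integral $f_0+\sum\lambda_i\log f_i$ with rational
$f_i$. The next notion is the planar counterpart of the composition condition.

\begin{D}
A center $c$ of $\omega$ is a {\em composition center} if there are a foliation
$\G$ on a smooth projective surface $S$ and a dominant rational map
$\varphi:\PP\dashrightarrow S$ with the following properties. The foliation of
$\omega$ is $\varphi^*\G$. For all small $s$ outside a countable set, $\varphi$
sends the annulus $\{H=s\}$ near $c$ into a leaf of $\G$ by a null-homotopic map.
\end{D}
For a real center, these annuli contain the closed trajectories. The basic example
is a {\em reversible} center, where $\varphi$ identifies the points exchanged by a
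reflection and folds each closed trajectory onto an arc.

Dulac [D] proved that quadratic centers are Darboux integrable, and Cerveau and
Lins Neto [CL1] extended this to $\F_2$. \Zol\ [Z] conjectured that cubic centers
are integrable or rationally reversible; see [CS] for a version in arbitrary
degree. The Hamiltonian, logarithmic and pull-back families are known to be
components of the center set [I], [M], [Za]. In degree three, computations over
finite fields indicate many components [BK], and new ones are still being found
[B]. Cubic systems with two centers were classified by computation under the
assumption of central symmetry [LL]. I know of no earlier result that covers all
cubic systems with two centers.

\medskip\noindent
{\bf 2.3. Main Results.} The condition on curves of degree $d-4$ below is void for
$d\le4$.

\begin{Th}\label{t1}
Let $d\ge2$, and let $\omega\in\F_d$ have $n>(d-2)^2$ centers that do not all lie
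on a curve of degree $d-4$. Then either $\omega$ is Darboux integrable, or $d\ge3$
and $\omega$ is a limit of forms in $\F_d$ having $n$ centers, at least
$n-(d-2)^2$ of which are composition centers.
\end{Th}
For centers of (\ref{sys}) in $\Co^2$ the condition on curves holds automatically.
Indeed, by B\'ezout's theorem a curve of degree $d-4$ contains at most
$d(d-4)<(d-2)^2$ isolated equilibria.

In degree three no passage to a limit is needed, and we can say more.

\begin{Th}\label{t2}
Suppose that $\omega\in\F_3$ has at least two centers and is not Darboux
integrable. Then:
\begin{itemize}
\item[(1)] all centers of $\omega$ lie on a line $R$;
\item[(2)] all of them are composition centers, with the same map $\varphi$;
\item[(3)] near each center at which $R$ is not tangent to a separatrix, there is
a holomorphic involution $\sigma$ with fixed set $R$ such that
$\varphi\circ\sigma=\varphi$ and $H\circ\sigma=H$.
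\end{itemize}
\end{Th}
Since $\varphi$ is generically finite, $\sigma$ is given by algebraic functions.

\begin{C}\label{c1}
(1) A real cubic system with two real centers is either Darboux integrable, or
reversible near each of them by a real algebraic involution that fixes the line
joining them pointwise.\\
(2) A cubic system with three non-collinear centers is Darboux integrable. In
particular, so is every cubic system with four centers in $\Co^2$.
\end{C}

For large $d$, about half as many centers as in Theorem \ref{t1} already force a
center to be a tangency with an algebraic foliation of a threefold.

\begin{Th}\label{t3}
Let $d\ge2$, and let $\omega\in\F_d$ have $n>\frac12(d-1)(d-2)$ centers that do
not all lie on a curve of degree $d-4$. Then either $\omega$ is Darboux
integrable, or it is a limit of forms $\omega'\in\F_d$ having $n$ centers and the
following property. For some smooth projective curve $B$ and some $b\in B$, the
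foliation of $\omega'$ on $\PP\times\{b\}$ extends to an algebraic foliation of
codimension one on $\PP\times B$ that is non-singular at one of these centers.
\end{Th}

\begin{R}{\rm
(1) Our results do not cover cubic systems with exactly one complex center. We do
not claim that the bound $(d-2)^2$ is optimal.\\
(2) It was conjectured that codimension one foliations of projective manifolds are
transversely projective or are pull-backs from surfaces, see [CLLPT]. For degree
three on $\mathbb P^n$, $n\ge3$, see [CL2]. We do not use this conjecture.\\
(3) The deformations in Section 3 are unfoldings in the sense of Suwa [S]; for the
global theory see [G]. The idea of Section 4 comes from Loray, Pereira and Touzet
[LPT2]: moving a rational curve along the leaves yields either a transverse
structure or a fibration. They work on a projective manifold. Our unfoldings are
not known in advance to be algebraic, so we prove the version we need.}
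\end{R}

\section{Deformations Preserving Centers.}
{\bf 3.1. Auxiliary Results.} We use four known facts.

\begin{itemize}
\item[(A)] Among the pairs $(\omega,c)$ with $c$ a non-degenerate zero of
$\omega$, the centers form a Zariski closed set. It is defined by the vanishing of
$d\omega(c)$ and of the focal values, which are the obstructions to a formal Morse
first integral, see [IY]. In particular, let $\omega_t$ depend holomorphically on
$t$. If $\omega_t\wedge dH=0$ for some $H\in\Co[[x,y,t]]$ with $H|_{t=0}$ Morse,
then the center persists for small $t$.

\item[(B)] Let $s$ be a section with isolated zeros of a rank two bundle $E$ on a
compact surface $S$. Then $\sum_p{\rm Res}_p(\psi/s)=0$ for every
$\psi\in H^0(K_S\otimes\det E)$, see [GH]. The residue at $p$ depends only on the
restriction of $\psi$ to the zero scheme of $s$. At a simple zero it is a nonzero
multiple of $\psi(p)$.

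\item[(C)] Let $\U$ be a foliation of any rank on a projective manifold $U$. There
are a dominant rational map $\pi:U\dashrightarrow Y$ and a foliation $\G$ on $Y$,
possibly of rank zero, with $\U=(d\pi)^{-1}\G$, such that $\pi$ contracts every
irreducible subvariety that is tangent to $\U$ and passes through a very general
point. This consequence of a theorem of Campana is in [LPT1, Section 2].

\item[(D)] (Seidenberg) After finitely many blow-ups of a foliated projective
surface, each point lies on at most two germs of invariant curves, see [Bru].
\end{itemize}

\noindent
{\bf 3.2. Unfoldings.} For $h\in V_{d+2}$ put
$D_\omega h:=h\,d\omega+\omega\wedge dh=h^2d(\omega/h)$. A form
$\omega_t+h_t\,dt$ is integrable if and only if $\eta=\dot\omega_t$ satisfies
\begin{equation}\label{unf}
\omega\wedge\eta=D_\omega h .
\end{equation}
We call a holomorphic family $(\omega_t,h_t)$ with this property, with $t$ in a
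disk $\Delta$ around $0$, an {\em unfolding}. For a linear vector field $A$ on
$\Co^3$, the pair $\eta=L_A\omega$, $h=\omega(A)$ solves (\ref{unf}). This follows
by contracting $\omega\wedge d\omega=0$ with $A$.

Fix $d\ge2$ and put $\gamma:=\frac12(d-2)(d-3)=\dim V_{d-4}$. Let $\mathcal P$ be
the variety of tuples $(\omega,c_1,\dots,c_n)$, where the $c_i$ are distinct
non-degenerate zeros of $\omega\in\F_d$ not all lying on a curve of degree $d-4$.
It is \'etale over $\F_d$, so its tangent vectors are forms
$\eta\in H^0(\Omega^1(d+2))$. We denote its points simply by $\omega$. The group
$GL_3$ acts on it by pull-back. Let $\mathcal C\subset\mathcal P$ be the closed
set where all the $c_i$ are centers.

The zero scheme $Z$ of $\omega$ has length $d^2+d+1$. Write
$Z=Z'\sqcup\{c_1,\dots,c_n\}$ and set
$$
\HH_\omega:=\{h\in V_{d+2}\ :\ h|_{Z'}=0\}.
$$

\begin{Lm}\label{dim}
$\dim\HH_\omega=8+n-\gamma$. The elements of $\HH_\omega$ that vanish at all the
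$c_i$ are the polynomials $\omega(A)$, and they form a space of dimension $8$.
\end{Lm}
\pf Contraction with $\omega$ gives the Koszul sequence
\begin{equation}\label{kos}
0\to\mathcal O(1-d)\to T_{\PP}\to I_Z(d+2)\to0 .
\end{equation}
Hence $H^0(I_Z(d+2))\cong H^0(T_{\PP})$, which is the second claim. Since
$\dim V_{d+2}-8=d^2+d+1-\gamma$, the image of $V_{d+2}$ in
$H^0(\mathcal O_Z(d+2))$ has codimension $\gamma$.

By (B), each $f\in V_{d-4}$ gives a functional $h\mapsto\sum{\rm Res}(fh/\omega)$
that vanishes on this image. If $f\ne0$, then $f(c_i)\ne0$ for some $i$, so the
functional is not supported on $Z'$. In particular it is nonzero, and we obtain in
this way all functionals vanishing on the image. Therefore $Z'$ imposes
independent conditions on $V_{d+2}$, which gives the first claim.\eop

Thus the spaces $\HH_\omega$ form a vector bundle $\HH$ on $\mathcal P$.

\begin{Proposition}\label{flow}
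Let $h$ be a regular section of $\HH$ on an affine open subset of $\mathcal P$. On
this subset there is a regular vector field $\eta$ that satisfies (\ref{unf}) at
the points of $\mathcal C$ and whose flow preserves $\mathcal C$.
\end{Proposition}
\pf Twist (\ref{kos}) by $\mathcal O(d-1)$. As $H^1(\mathcal O)$,
$H^2(\mathcal O)$ and $H^1(\Omega^1(d+2))$ vanish, we get an exact sequence of
vector bundles on $\mathcal P$:
$$
H^0(\Omega^1(d+2))\stackrel{\omega\wedge}{\longrightarrow}H^0(\Omega^2(2d+4))
\longrightarrow H^0(\Omega^2(2d+4)|_Z)\longrightarrow0 .
$$
It splits on affine sets. The restriction of $D_\omega h$ to $Z$ is zero on $Z'$
and equals $h(c_i)\,d\omega(c_i)$ at $c_i$. So there is a regular $\eta$ such that
$D_\omega h-\omega\wedge\eta$ is a linear combination of the $d\omega(c_i)$ with
regular coefficients. On $\mathcal C$ this difference is zero.

Let $\omega_t$ be a trajectory of $\eta$ with $\omega_0\in\mathcal C$. In local
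coordinates at each center of $\omega_0$, we construct by induction on $k$ series
$H,g\in\Co[[x,y,t]]$, with $g$ invertible and $H|_{t=0}$ Morse, such that
$$
\omega\equiv g\,dH \pmod{t^k},\qquad h\equiv g\dot H\pmod{t^{k-1}} .
$$
Here $d$ does not act on $t$. For $k=1$ this is the definition of a center.

Assume the congruences for $k$ at all $n$ centers. Evaluating at $c_i(t)$, we get
$dH\equiv0$ and hence $d\omega\equiv0$ modulo $t^k$. Therefore
$D_\omega h\equiv\omega\wedge\dot\omega$ modulo $t^k$. Add a multiple of $t^k$ to
$H$ so that $h\equiv g\dot H$ modulo $t^k$. Since
$d\omega\equiv g^{-1}dg\wedge\omega$, we have, modulo $t^k$,
$$
\partial_t(\omega\wedge dH)\equiv g^{-1}\dot\omega\wedge\omega+\omega\wedge d(h/g)
\equiv g^{-1}(D_\omega h-\omega\wedge\dot\omega)\equiv0 .
$$
Thus $\omega\wedge dH\equiv0$ modulo $t^{k+1}$. Write $\omega-g\,dH=t^k\beta$.
Then $\beta\wedge dH=0$ at $t=0$, so there $\beta=g_1\,dH$, because the partial
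derivatives of a Morse function are coprime. Replacing $g$ by $g+t^kg_1$ completes
the induction. By (A), $\omega_t\in\mathcal C$.\eop

\noindent
{\bf 3.3. The Variety $\M$.} Fix $\omega_0\in\mathcal C$ and a frame of $\HH$ on
an affine neighbourhood of $\omega_0$. Let $\xi_1,\dots,\xi_N$ be the
corresponding vector fields of Proposition \ref{flow}, together with generators of
the action of $GL_3$. On $\mathcal C$, each $\xi_j$ solves (\ref{unf}) with a
regular section $h_j$ of $\HH$.

Consider the regular functions that vanish at all points
\begin{equation}\label{comp}
\exp(t_1\xi_{j_1})\cdots\exp(t_k\xi_{j_k})\,\omega_0,\qquad t_1,\dots,t_k\ \mbox{small}.
\end{equation}
They form a prime ideal, because the sets (\ref{comp}) are images of polydisks and
any two of them lie in a third. The ideal consists of the functions all of whose
iterated derivatives along the $\xi_j$ vanish at $\omega_0$, so it is stable under
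the $\xi_j$. Let $\M$ be the closure in $\mathcal P$ of its zero set. Then $\M$ is
irreducible and $GL_3$-invariant, $\omega_0\in\M\subset\mathcal C$, and all
$\xi_j$ are tangent to $\M$.

\begin{Lm}\label{arc}
Let $h_0\in\HH_{\omega_0}$ and let $\Sigma\ne\M$ be a Zariski closed subset of
$\M$. There is an unfolding $(\omega_t,h_t)$ starting at $(\omega_0,h_0)$, with
$\omega_t\in\M$ and $h_t\in\HH_{\omega_t}$, such that $\omega_t\notin\Sigma$ for
$t\ne0$.
\end{Lm}
\pf Some point (\ref{comp}) with positive real $t_i$ lies outside $\Sigma$. It is
the endpoint of a solution of $\dot\omega=\sum u_j(t)\xi_j(\omega)$ on an interval
$[0,T]$, with piecewise constant $u_j$. Approximate the $u_j$ in $L^1[0,T]$ by
polynomials satisfying $\sum u_j(0)h_j(\omega_0)=h_0$. The new solution is
holomorphic near $[0,T]$ and ends outside $\Sigma$, so it meets $\Sigma$ only for
isolated values of $t$. Restrict it to a small disk around $0$ and put
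$h_t=\sum u_j(t)h_j(\omega_t)$.\eop

\noindent
{\bf 3.4. A Criterion for Composition.}

\begin{Lm}\label{crit}
Let $(\omega_t,h_t)$ be an unfolding. Assume that the foliation of
$\omega_t+h_t\,dt$ is the pull-back of a foliation $\G$ on a projective surface
$S$ by a meromorphic map $\Phi:\PP\times\Delta\dashrightarrow S$, and that
$\varphi:=\Phi|_{t=0}$ is dominant. Then every center $c$ of $\omega_0$ with
$h_0(c)\ne0$ is a composition center, with the map $\varphi$.
\end{Lm}
\pf Passing to a birational model, we may assume that $S$ is smooth and as in (D).
Since $h_0(c)\ne0$, near $(c,0)$ there is a first integral $\widetilde H$ such
that $(x,y,\widetilde H)$ are coordinates on a polydisk $W$. Its restriction $H$
to $t=0$ is a Morse first integral of $\omega_0$.

Choose a proper modification $W'\to W$, with $W'$ smooth, on which $\Phi$ becomes
a holomorphic map $\Phi'$. Let $L_s\subset W'$ be the level set
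$\{\widetilde H=s\}$. For $s$ outside a countable set, $L_s$ is smooth and is a
proper modification of a bidisk, so it is simply connected. Moreover, the annulus
$\{H=s\}$ lifts to $L_s$, and $\Phi'|_{L_s}$ is tangent to $\G$.

Let $e$ be a singular point of $\G$, and let $\Gamma$ be the union of the local
invariant curves through $e$. If $q\in L_s$ and $\Phi'(q)=e$, then every germ of a
curve in $L_s$ through $q$ is mapped into $\Gamma$. Hence a neighbourhood of $q$
in $L_s$ lies in $\Phi'^{-1}(\Gamma)$. The latter is a nowhere dense analytic
subset of an open set, and it has countably many components. So this happens for
only countably many $s$.

For the remaining $s$, the map $\Phi'$ sends $L_s$ into a single leaf. The map of
the annulus into this leaf factors through $L_s$, so it is null-homotopic.\eop

\section{Restriction to a Line.}
In this section we assume that
\begin{equation}\label{star}
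D_\omega h\ne0\quad\mbox{for generic }\omega\in\M\mbox{ and all nonzero }h\in V_{d+2}.
\end{equation}
Let $K=\Co(\M)$, and regard $\omega$ as a form with coefficients in $K$. Let $\DD$
be the $K$-space of derivations $\xi$ of $K$ over $\Co$ such that
$\omega\wedge\xi\omega=D_\omega h_\xi$ for some $h_\xi\in V_{d+2}\otimes K$. By
(\ref{star}), $h_\xi$ is unique and is $K$-linear in $\xi$. The space $\DD$
contains all $\xi_j$. It defines a $GL_3$-invariant distribution
$\DD_\omega\subset T_\omega\M$ on a dense open set. Our goal is

\begin{Proposition}\label{key}
There are a projective variety $Y$, a foliation $\G$ on $Y$ and a dominant
rational map $\Phi:\PP\times\M\dashrightarrow Y$ with the following properties.
\begin{itemize}
\item[(a)] $\Phi(p,g^*\omega)=\Phi(gp,\omega)$ for $g\in GL_3$.
\item[(b)] Let $(p,\omega)$ be generic, $w\in T_p\PP$ and $\xi\in\DD_\omega$. Then
$d\Phi(w,\xi)\in\G$ if and only if $\omega(w)+h_\xi(p)=0$.
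\item[(c)] Let $\omega$ be generic, let $\ell$ be a generic line, and let
$\xi\in\DD_\omega$. If $h_\xi|_\ell=0$, then $d\Phi(0,\xi)=0$ along $\ell$.
\end{itemize}
\end{Proposition}

Write $\omega=a\,dx+b\,dy$ and $\ell_0=\{y=0\}$. As $\M$ is $GL_3$-invariant,
$a(x,0)\ne0$ in $K[x]$. For $\xi\in\DD$ put
$$
v_\xi:=\frac{h_\xi(x,0)}{a(x,0)}\in K(x),\qquad \widehat\xi:=\xi-v_\xi\,\partial_x .
$$

\begin{Lm}\label{lie}
$\DD$ is closed under brackets, and the map $\xi\mapsto\widehat\xi$ preserves
brackets.
\end{Lm}
\pf Put $\delta=\partial_y-(b/a)\partial_x$. For rational $h$, the equation
$\omega\wedge\xi\omega=D_\omega h$ is equivalent to
$[\xi-(h/a)\partial_x,\delta]=0$. Indeed, both conditions are unchanged when
$\omega$ and $h$ are divided by $a$, and for $a=1$ both read
$\xi b=hb_x+h_y-bh_x$.

Let $\xi,\chi\in\DD$. The bracket of $\xi-(h_\xi/a)\partial_x$ and
$\chi-(h_\chi/a)\partial_x$ commutes with $\delta$. It equals
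$[\xi,\chi]-(h/a)\partial_x$, where
$$
h=\xi h_\chi-\chi h_\xi+\beta(\partial_x)/a,\qquad
\beta:=h_\xi(\chi\omega-dh_\chi)-h_\chi(\xi\omega-dh_\xi).
$$
By (\ref{unf}), $\omega\wedge\beta=0$ on $\Co^3$. The coefficients of $\omega$ are
coprime, so $\beta=f\omega$ with $f\in V_{d+2}\otimes K$. Thus
$h\in V_{d+2}\otimes K$, whence $[\xi,\chi]\in\DD$ and $h=h_{[\xi,\chi]}$. It
remains to set $y=0$.\eop

Let $\ZZ=\{\zeta\in\DD:v_\zeta=0\}$, and let $E\subset K$ be the subfield
annihilated by $\ZZ$. Put $W=\{v_\xi:\xi\in\DD\}$.

\begin{Lm}\label{desc}
There are $\chi_1,\dots,\chi_m\in\DD$ such that the $v_{\chi_i}$ belong to $E(x)$
and form a basis of $W$ over $K$. The $\chi_i$ preserve $E$, and each
$[\chi_i,\chi_j]$ is an $E$-linear combination of them modulo $\ZZ$.
\end{Lm}
\pf For $\zeta\in\ZZ$, Lemma \ref{lie} gives $v_{[\zeta,\xi]}=\zeta v_\xi$. So $W$
is stable under $\ZZ$. Let $q\in K[x]$ be the monic least common denominator of
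$W$, and extend $\zeta$ to the algebraic closure of $K$. If $\zeta$ did not
annihilate some root of $q$, it would increase the maximal order of the poles of
$W$ at that root. Hence $q\in E[x]$, and $qW\subset K[x]$ is stable under $\ZZ$.
Its reduced echelon basis is therefore annihilated by $\ZZ$. This gives the
$\chi_i$.

Now $[\zeta,\chi_i]\in\ZZ$ for all $\zeta\in\ZZ$, so $\chi_i$ preserves $E$. By
Lemma \ref{lie}, $v_{[\chi_i,\chi_j]}\in E(x)$. Its coordinates in the basis
$v_{\chi_i}$ are then annihilated by $\ZZ$.\eop

\begin{Lm}\label{ind}
The restrictions of $\chi_1,\dots,\chi_m$ to $E$ are linearly independent.
\end{Lm}
\pf Let $\mathcal I=\{\iota\in\DD:\iota E=0\}$. Suppose that
$W':=\{v_\iota:\iota\in\mathcal I\}$ is nonzero. We will contradict (\ref{star}).

Define $\nabla_\xi v$ by $[\widehat\xi,v\partial_x]=(\nabla_\xi v)\partial_x$. By
Lemma \ref{lie}, this is a flat connection along $\DD$ on $K(x)$. We claim that it
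preserves $W'$. By $K$-linearity it suffices to take $\xi\in\ZZ$ or $\xi=\chi_i$.
For $\iota\in\mathcal I$ we then have $\iota v_\xi=0$ and
$[\xi,\iota]\in\mathcal I$. Since $v_\iota\partial_x=\iota-\widehat\iota$,
$$
[\widehat\xi,v_\iota\partial_x]=[\xi,\iota]-\widehat{[\xi,\iota]}
=v_{[\xi,\iota]}\partial_x ,
$$
which proves the claim.

Fix a generic $\omega\in\M$ and pull back $(W',\nabla)$ by $g\mapsto g^*\omega$.
We obtain a flat bundle near the identity of $GL_3$. Take a nonzero horizontal
section $v=\theta(x,g)/a_g(x,0)$. Here $a_g$ is the coefficient $a$ of
$g^*\omega$, and $\theta$ is holomorphic in $g$ and polynomial of degree at most
$d+2$ in $x$.

Consider the submersion $e(x,g)=g\cdot(x,0,1)\in\Co^3$. The form $e^*\omega$ takes
the value $a_g(x,0)$ on $\partial_x$, and the value $(g^*\omega)(A)(x,0,1)$ on a
left-invariant field $A$. So its kernel is spanned by the corresponding fields
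$\widehat A$. These span an involutive distribution and commute with
$v\partial_x$, on which $e^*\omega/\theta$ equals $1$. Hence $e^*\omega/\theta$ is
closed.

Contracting $d(e^*\omega/\theta)=0$ with vectors tangent to the fibres of $e$, we
see that locally $\theta=h\circ e$, where $h\ne0$ is holomorphic on a ball in
$\Co^3$ and $D_\omega h=0$. The restrictions of $h$ to an open set of affine lines
are polynomials of degree at most $d+2$, so $h$ is a polynomial. Contracting
$D_\omega h=0$ with the Euler field shows that $h$ is homogeneous of degree $d+2$.
This contradicts (\ref{star}).\eop

\noindent
{\bf Proof of Proposition \ref{key}.} As a subfield of $K$, the field $E$ is
finitely generated. Let $M$ be a projective manifold with $\Co(M)=E$, put
$U=\ell_0\times M$, and let $\rho:\ell_0\times\M\dashrightarrow U$ be the natural
map. By Lemma \ref{desc}, the fields $\widehat\chi_i$ span a foliation $\U$ on
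$U$, and $d\rho(\widehat\xi)\in\U$ for all $\xi\in\DD$. By Lemma \ref{ind},
$\partial_x\notin\U$. Hence, at a generic point,
\begin{equation}\label{iff}
d\rho(\xi)\in\U\iff h_\xi(x,0)=0\qquad(\xi\in\DD_\omega).
\end{equation}
Let $\pi$, $Y$ and $\G$ be given by (C), and put $\Psi=\pi\circ\rho$.

For $p\in\PP$, consider the smooth irreducible variety
$$
F_p=\{(x,g)\in\ell_0\times GL_3\ :\ gx=p\}.
$$
The form $e^*\omega$ vanishes on $F_p$, so $F_p$ is tangent to the span of the
fields $\widehat A$. Its image under $(x,g)\mapsto\rho(x,g^*\omega)$ is therefore
tangent to $\U$. For very general $(p,\omega)$ this image passes through a very
general point of $U$, and so $\pi$ contracts it. Consequently
$\Psi(x,g^*\omega)=\Phi(gx,\omega)$ for a rational map $\Phi$. This map extends
$\Psi$ and satisfies (a).

By (a), it suffices to prove (b) for $p\in\ell_0$ and (c) for $\ell=\ell_0$. Both
$d\Phi$ and $\omega(w)+h_\xi(p)$ vanish on the vectors
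$(w,\xi)=(-A(p),L_A\omega)$. Adding such a vector, we may assume that $w=0$. Then
(b) is (\ref{iff}). Finally, if $h_\xi|_{\ell_0}=0$, then $\xi\in\ZZ_\omega$ and
$d\rho(\xi)=0$. This proves (c).\eop

\section{Proofs of Theorems \ref{t1}, \ref{t2} and \ref{t3}.}
Denote the given form, with its $n$ centers marked, by $\omega_0$. Let $\M$ be as
in Section 3.3.

For a fixed $k$, the forms $\omega$ such that $f_1\omega/f_2$ is closed for some
nonzero $f_1\in V_k$ and $f_2\in V_{k+d+2}$ make up a Zariski closed set, since
$f_1$ and $f_2$ range over projective spaces. So $\omega_0$ is Darboux integrable
if the generic forms in $\M$ have rational integrating factors of bounded degree.
{\em From now on we assume that $\omega_0$ is not Darboux integrable.} Then
(\ref{star}) holds and Proposition \ref{key} applies.

\medskip\noindent
{\bf 5.1. Proof of Theorem \ref{t1}.} We need an elementary estimate.

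\begin{Lm}\label{count}
Let $V$ be a finite-dimensional space of rational maps
$\Co^2\dashrightarrow\Co^r$. If its restriction to a generic line has dimension
$k$, then $\dim V\le\frac12k(k+1)$.
\end{Lm}
\pf For $k=0$ this is clear. Otherwise, let $V'$ be the kernel of the restriction
to a generic line $\ell$, and let $\ell'$ be a second generic line. All elements
of $V'$ vanish at $\ell\cap\ell'$, but not all elements of $V$ do. So the
restriction of $V'$ to $\ell'$ has dimension at most $k-1$. Now use
induction.\eop

Fix a generic $\omega\in\M$ and put $\varphi=\Phi(\cdot,\omega)$. By (b),
$\ker d\varphi\subset\ker\omega$ at a generic point. If $\varphi$ had rank one, it
would give a rational first integral of degree bounded independently of $\omega$,
which we have excluded. So $\varphi$ has rank two.

Every $h\in\HH_\omega$ equals $h_\xi$ for some $\xi\in\DD_\omega$, because the
$\xi_j$ are tangent to $\M$. Put $s_h=d\Phi(0,\xi)$. This is a rational section of
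$\varphi^*T_Y$, and by (c) it depends only on $h$. Let $\nu_h$ be its class modulo
the image of $d\varphi$, and let
$$
\HH^0_\omega=\{h\in\HH_\omega\ :\ \nu_h=0\}.
$$
For $h\in\HH^0_\omega$ we have $s_h=d\varphi(w_h)$ for a unique rational vector
field $w_h$ on $\PP$. Applying (b) to the vector $(-w_h,\xi)$, we get
\begin{equation}\label{wh}
\omega(w_h)=h .
\end{equation}
By (a), $h=\omega(A)$ belongs to $\HH^0_\omega$, with $w_h=A$.

Let $\ell$ be a generic line. By (c), $s_h|_\ell$ depends only on $h|_\ell$. Hence
\begin{equation}\label{bound}
\dim\{s_h|_\ell\ :\ h\in\HH_\omega\}\le d+3 .
\end{equation}
The global vector fields on $\PP$ form a space of dimension $8$, and those
vanishing on $\ell$ form a subspace of dimension $3$. So the sections
$d\varphi(A)|_\ell$ account for five of the dimensions in (\ref{bound}), and the
$\nu_h|_\ell$ span at most $d-2$ dimensions. Lemmas \ref{dim} and \ref{count} give
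\begin{equation}\label{h0}
\dim\HH^0_\omega\ge8+n-\gamma-\tfrac12(d-1)(d-2)=8+n-(d-2)^2>8 .
\end{equation}
Thus some $w_h$ is not a global vector field. It has a curve of poles, which meets
$\ell$, so it accounts for a sixth dimension in (\ref{bound}). For $d=2$ this is
impossible, and the theorem follows. For $d=3$ it shows that
\begin{equation}\label{all}
\HH^0_\omega=\HH_\omega .
\end{equation}

Let $d\ge3$. By (\ref{h0}) and Lemma \ref{dim}, some $h\in\HH^0_\omega$ is nonzero
at $n-(d-2)^2$ or more of the centers. The spaces $\HH^0_\omega$ form a subbundle
of $\HH$ over a dense open subset of $\M$. Extend $h$ to a local section
$\sum u_jh_j$ of this subbundle and follow the vector field $\sum u_j\xi_j$. We
get an unfolding $(\omega_t,h_t)$ starting at $(\omega,h)$.

The map $(p,t)\mapsto\Phi(p,\omega_t)$ is constant along the trajectories of
$\partial_t-w_{h_t}$. So it takes values in the closure $S$ of $\varphi(\PP)$,
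which is a projective surface. By (b), $T_S\cap\G$ is a foliation by curves on
$S$, and its pull-back is the foliation of $\omega_t+h_t\,dt$. By Lemma
\ref{crit}, the centers at which $h\ne0$ are composition centers of $\omega$.
Since $\omega_0$ is a limit of generic points of $\M$, the theorem is proved.\eop

\noindent
{\bf 5.2. Proof of Theorem \ref{t2}.} Mark all $n\ge2$ centers of $\omega_0$. Here
$\gamma=0$. By Lemma \ref{dim}, elements of $\HH_\omega$ take arbitrary values at
the centers, for every $\omega\in\M$. For generic $\omega$, the field $w_h$ is
defined for all $h\in\HH_\omega$ by (\ref{all}). Let $R$ be the union of the
curves of poles of these fields. By (\ref{wh}), $R$ contains all the marked
centers.

\begin{Lm}\label{line}
$R$ is a line, and the poles of the $w_h$ along $R$ are at most simple.
\end{Lm}
\pf For a generic line $\ell$, let $\HH(\ell)$ consist of those $h$ for which
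$w_h|_\ell$ has no poles. By (\ref{bound}) it is a hyperplane in $\HH_\omega$. It
cannot be independent of $\ell$. Otherwise the fields $w_h$ with $h\in\HH(\ell)$
would all be global, whereas $\dim\HH(\ell)=7+n>8$.

Let $p$ be a generic point of a component of $R$, with local equation $y=0$. Let
$k$ be the maximal order of the poles along this component, and write
$w_h=u_h/y^k$. The proper subspace $\HH(p)=\{h:u_h(p)=0\}$ contains $\HH(\ell)$
for a generic line $\ell$ through $p$. Hence $\HH(p)=\HH(\ell)$.

If $\deg R\ge2$, a generic line joins two points $p_1,p_2\in R$ that can be varied
independently. Then $\HH(p_1)=\HH(\ell)=\HH(p_2)$ is constant, which is
impossible. So $R$ is a line.

If $u_h(p)=0$, then $h\in\HH(\ell)$ for all generic lines $\ell$ through $p$, so
$u_h$ vanishes at $p$ to order at least $k$. Suppose that $k\ge2$. Choose
$h(p)\in\HH(p)$ depending holomorphically on $p\in R$. Differentiating
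$u_{h(p)}(p)=0$ along $R$ gives $h'(p)\in\HH(p)$. So $\HH(p)$ is constant, which
is again impossible.\eop

Collinearity is a closed condition, so (1) holds for $\omega_0$.

Choose $h_0\in\HH_{\omega_0}$ that is nonzero at all centers. By Lemma \ref{arc},
there is an unfolding $(\omega_t,h_t)$ starting at $(\omega_0,h_0)$ with
$\omega_t$ generic for $t\ne0$. Let $l_t$ be a linear form, holomorphic in $t$,
that defines the line through the marked centers of $\omega_t$. For $t\ne0$, Lemma
\ref{line} shows that $u_t:=l_tw_{h_t}$ is a global section of $T_{\PP}(1)$, and
\begin{equation}\label{ut}
\omega_t(u_t)=l_th_t .
\end{equation}
By (\ref{kos}), contraction with $\omega_0$ is injective on $H^0(T_{\PP}(1))$. So
$u_t$ extends holomorphically to $t=0$.

The meromorphic map $(p,t)\mapsto\Phi(p,\omega_t)$ is constant along the
trajectories of
$$
V=l_t\,\partial_t-u_t .
$$
This field is transverse to each plane $\{t={\rm const}\}$ outside the line
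$\{l_t=0\}$. Hence the map takes values in a projective surface $S$, and its
restriction $\varphi$ to $t=0$ is dominant. As in Section 5.1, (b) shows that the
foliation of the unfolding is a pull-back from $S$. Lemma \ref{crit} now gives
(2).

Let $c$ be a center of $\omega_0=g\,dH$, and let $Q$ be the Hessian form of $H$ at
$c$. Differentiating (\ref{ut}) at $c$ for $t=0$, we get
$$
g(c)\,Q(u_0(c),\cdot)=h_0(c)\,dl_0 .
$$
So $u_0(c)$ is a nonzero vector that is $Q$-orthogonal to the line $R=\{l_0=0\}$.
If $R$ is not tangent to a separatrix, then $R$ is not $Q$-isotropic, and so
$u_0(c)$ is transverse to $R$. Thus at $(c,0)$ we have $V\ne0$, $V(t)=0$ and
$V(V(t))\ne0$.

It follows that $t$ has a unique critical point on each nearby local trajectory of
$V$. This point is non-degenerate and lies on $\{l_t=0\}$. Exchanging the two
points where a trajectory meets $\{t=0\}$ defines a holomorphic involution
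$\sigma$ with fixed set $R$. Both $\Phi$ and the local first integral
$\widetilde H$ of the unfolding are constant along $V$, and $H$ is a function of
$\widetilde H|_{t=0}$. Hence $\sigma$ preserves $\varphi$ and $H$. This proves
(3).\eop

\noindent
{\bf Proof of Corollary \ref{c1}.} Foliations of degree at most one are linear,
and hence Darboux integrable. Degree two is covered by Theorem \ref{t1}. So we may
assume that the foliation has degree three.

For (1), apply the preceding proof with only the two real centers marked. The
fields $\xi_j$, the polynomial $h_0$ and the polynomials $u_j$ of Lemma \ref{arc}
can be chosen real, and then $\sigma$ is real. A real line is never tangent to a
separatrix of a real center, so $\sigma$ exists at both centers.

The first claim of (2) is Theorem \ref{t2}(1). The second follows because a line
contains at most three isolated equilibria of a cubic system.\eop

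\noindent
{\bf 5.3. Proof of Theorem \ref{t3}.} We use the notation of the proof of
Proposition \ref{key}. Apply (C) to the foliation $\mathcal N$ on $M$ spanned by
the $\chi_i$. We obtain a map $M\dashrightarrow M'$ whose fibres are tangent to
$\mathcal N$. Let $\M_1$ be the component, through a generic point $\omega$, of a
fibre of the composite $\M\dashrightarrow M'$. Then
$\ZZ_\omega\subset T_\omega\M_1$. The images in $M$ of the $GL_3$-orbits are
tangent to $\mathcal N$, so they are contracted. Hence $\M_1$ is $GL_3$-invariant.

We claim that $T\M_1\subset\DD$. A tangent vector $\tau$ of $\M_1$ has the same
image in $TM$ as a unique combination $\sum\lambda_i\chi_i$. Therefore $\rho^*\U$
restricts on $\ell_0\times\M_1$ to the codimension one foliation spanned by the
vectors $\tau-\sum\lambda_iv_{\chi_i}\partial_x$. Pull it back to
$\ell_0\times GL_3\times\M_1$ by $(x,g,\omega)\mapsto(x,g^*\omega)$. The result is
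tangent to the connected fibres $F_p\times\{\omega\}$ of the submersion
$(x,g,\omega)\mapsto(gx,\omega)$. So it descends to an algebraic foliation on
$\PP\times\M_1$.

This foliation has an equation $\omega(w)+h_\tau=0$, where $h_\tau$ is a
homogeneous rational function of degree $d+2$. By construction, the restriction of
$h_\tau$ to a generic line is a polynomial. So $h_\tau$ has no poles and belongs
to $V_{d+2}$. Integrability gives (\ref{unf}), and the claim follows.

By hypothesis $n\ge\gamma+d-1$. So the elements of $\HH_\omega$ that vanish on
$\ell_0$ form a space of dimension at least $8+n-\gamma-(d+3)\ge4$. For generic
$\omega$ the line $\ell_0$ avoids $Z$. Restricting (\ref{kos}) to $\ell_0$, we see
that $\omega(A)|_{\ell_0}=0$ only if the vector field $A$ on $\PP$ vanishes on
$\ell_0$, and such fields form a space of dimension $3$. By Lemma \ref{dim}, there
is therefore a vector $\xi\in\ZZ_\omega$ with $h_\xi(c_i)\ne0$ for some $i$.

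Take an algebraic curve in $\M_1$ that is smooth at $\omega$ and tangent to $\xi$,
and let $B$ be its smooth completion. By the claim, the forms along this curve
give an algebraic unfolding. It defines a foliation on $\PP\times B$ that is
non-singular at $(c_i,\omega)$. Since $\omega_0$ is a limit of generic points of
$\M$, the theorem is proved.\eop

\end{document}
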